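# Sharifi's conjecture via unbounded denominators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Sharifi's conjecture that the map sending Manin symbols to Steinberg symbols of cyclotomic units identifies, away from 2, the plus part of the Eisenstein quotient of $H_1(X_1(M),\mathbb Z)$ with the plus part of $K_2(\mathbb Z[\zeta_M])$. There is no hypothesis on $M$. The McCallum–Sharifi conjecture follows.

## 1. Introduction

Let $M\ge4$, let $\zeta=e^{2\pi i/M}$, and let $p$ be an odd prime. Let $I$ be the ideal generated by the Hecke operators $T_r-r-\langle r\rangle$ for primes $r\nmid M$ and $U_v^*-1$ for primes $v\mid M$. Put
$$\mathsf P_M=\big(H_1(X_1(M),\mathbb Z_p)/I\big)^+,\qquad \mathsf K_M=\big(K_2(\mathbb Z[\zeta])\otimes\mathbb Z_p\big)^+,$$
where $+$ refers to complex conjugation.

Busuioc [Bu] and Sharifi [Sh11] introduced the map on Manin symbols
$$[a:b]\longmapsto\{1-\zeta^a,1-\zeta^b\}^+\qquad(a,b\not\equiv0 \bmod M).$$
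It induces $\varpi:\mathsf P_M\to\mathsf K_M$. Sharifi conjectured that $\varpi$ is an isomorphism. We use the formulation for all levels in [SV, Conj. 4.3.5], whose conventions differ from those of [Sh11] by the Atkin–Lehner involution.

**Theorem A.** *The map $\varpi:\mathsf P_M\to\mathsf K_M$ is an isomorphism for every $M\ge4$ and every odd prime $p$.*

Surjectivity for $M=p$ gives the conjecture of McCallum and Sharifi [MS, Conj. 5.3], in the form [Sh07, Conj. 1.1] that does not assume Vandiver's conjecture.

**Corollary B.** *The minus parts of the cup products of cyclotomic $p$-units generate $\mathrm{Cl}(\mathbb Q(\mu_p))^-\otimes\mu_p$.*

We also identify the inverse, which comes from the Galois action, as Sharifi predicted.

**Theorem C.** *Suppose $p\mid M$. The Galois action on the homology of $X_1(M)$ defines a surjection $\Upsilon:\mathsf K_M\to\mathsf P_M$ (see §4), and $\varpi\circ\Upsilon=\epsilon$. Here $\epsilon=\pm1$ depends only on sign conventions.*

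Our $\Upsilon$ is normalized by Siegel units. We do not compare this normalization with that of [FK], and we make no claim at $p=2$.

**Previous results.** That $\varpi$ kills $I$ was proved in stages by Fukaya–Kato [FK], Sharifi–Venkatesh [SV], Lecouturier–Wang [LW] and Xu; see the survey [Sh26].

The main result on bijectivity is due to Fukaya and Kato. They work in the tower of levels $Np^n$, with $p\ge5$ and $p\nmid N\varphi(N)$, on suitable character components. They prove $\xi'\,\Upsilon\circ\varpi=\xi'$ modulo $p$-torsion, where $\xi'$ is the derivative of a $p$-adic $L$-function $\xi$. This gives the conjecture up to $p$-torsion provided $\xi$ has no multiple zeros, which is not known in general.

Ohta [Oh] proved that $\Upsilon$ is an isomorphism under hypotheses on the level and character, after conditional results of Wake and Wang-Erickson [WWE]. Exceptional characters are studied in [SW] and [Ma]. Corollary B was proved for $p<1000$ in [Sh07].

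**Method.** Chi, Liu and Nie [CLN], adapting an idea of Yin, prove the Manin constant conjecture by lifting a modular parametrization through an isogeny. The lift has an integral $q$-expansion. The unbounded denominators theorem [CDT] therefore makes it invariant under a congruence subgroup, and Wohlfahrt's theorem determines its level.

In §3 we apply this idea to the isogeny $t\mapsto t^{p^n}$ of $\mathbb G_m$. The result is a $q$-expansion principle for étale cohomology classes. It shows that $\Upsilon$ is surjective, and that Galois-invariant Eisenstein classes come from Siegel units. For rational classes modulo $p$, the same product expansions are used by Najman, Nie, Wei, Zhu and Zou [N+] to prove the generalized Ogg conjecture.

In §5 we lift $\varpi$ to a relative $K$-group at an auxiliary level, using the construction of [SV]. In §6 we evaluate this lift on $(T_r-r-1)e$, for a path $e$ between two cusps, in two ways. The models here are Mazur's winding homomorphism and the appearance of cyclotomic units in [FK, Thm. 9.6.3]. This proves Theorem C up to an error that is independent of the auxiliary level. In §7 we choose the auxiliary level so as to divide the error away.

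## 2. Notation and standard facts

Until §7.3 we assume $p\mid M$.

Let $G=\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ and $G_\infty=\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q^{\rm ab})$. Let $\iota$ be complex conjugation and $\chi$ the $p$-adic cyclotomic character. Fix embeddings $\overline{\mathbb Q}\subset\overline{\mathbb Q}_v$, with decomposition groups $D_v$. We identify $\mu_{p^\infty}$ with $\mathbb Q_p/\mathbb Z_p$, as a group, by the complex exponential.

Put $\Delta=(\mathbb Z/M)^\times/\pm1$ and $\Lambda=\mathbb Z_p[\Delta]$, with group elements $[a]$. Write $[\sigma]$ for the image of $\sigma\in G$ in $\Delta$, and set
$$\delta(\sigma)=\chi(\sigma)[\sigma]^{-1}\in\Lambda^\times .$$
Pontryagin duals $(\cdot)^\vee$ carry the transposed $\Lambda$-action.

Call a squarefree integer $m\geq 1$ prime to $M$ *admissible* if, for every prime $\ell\mid m$, we have $\ell\equiv-1 \bmod p$ and $[\ell]$ has $p$-power order. Then
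$$\omega_m=\sum_{d\mid m}\frac{\mu(d)}d[d]=\prod_{\ell\mid m}(1-\ell^{-1}[\ell])\in\Lambda^\times .$$
Throughout, $m$ is admissible, and $v,\ell,r$ denote primes with $v\mid M$, $\ell\mid m$ and $r\nmid Mm$.

### 2.1. Modular curves

Let $Y/\mathbb Q$ classify triples $(E,P,C)$, where $P$ is a point of order $M$ and $C$ is a cyclic subgroup of order $m$. Let $X$ be its compactification. Put
$$\mathcal T=H_1(X(\mathbb C),\mathbb Z_p)\subset\widetilde{\mathcal T}=H_1(X(\mathbb C),\text{cusps};\mathbb Z_p).$$
These are $G$-modules. The quotient is torsion-free, and the cusps are defined over $\mathbb Q(\mu_{Mm})$.

The following correspondences act covariantly and commute with $G$.

- $\langle a\rangle(E,P,C)=(E,aP,C)$. This gives the $\Lambda$-action.
- For a prime $s\nmid M$, $T_s(E,P,C)=\sum(E/D,P,C)$, summed over subgroups $D\not\subset C$ of order $s$.
- $U_v^*(E,P,C)$ is the sum of the $v$ triples $(E',P',C')$ that map to $(E,P,C)$ by an isogeny of degree $v$. There is one such isogeny $E'\to E$, and $P'$ runs over the preimages of $P$.

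Let $I$ be generated by all $T_r-r-\langle r\rangle$, $T_\ell-\ell$ and $U_v^*-1$. For $d\mid m$ define $\pi_d:X\to X_1(M)$ by $(E,P,C)\mapsto(E/C[d],P)$.

For an arithmetic Frobenius $\mathrm{Fr}$ at $r$, the Eichler–Shimura relation on $\widetilde{\mathcal T}$ reads
$$T_r=\mathrm{Fr}+r\langle r\rangle\mathrm{Fr}^{-1}.\tag{2.1}$$

Put $\rho(\sigma)=[\sigma]^{-1}\sigma$, acting on $\mathcal T$. If $m=1$ and $v\ne p$, then
$$(\rho(\sigma')-\delta(\sigma'))(\rho(\sigma)-1)=0\quad\text{on }\mathcal T/I\mathcal T\qquad(\sigma,\sigma'\in D_v).\tag{2.2}$$

Indeed, $\mathcal T/I\mathcal T$ is a quotient of the direct summand $\mathcal T'$ of $\mathcal T$ on which all $U_v^*$ are invertible. The Atkin–Lehner involution conjugates $\langle r\rangle^{-1}T_r$ and $U_v^*$ to the usual operators $T_r$ and $U_v$. They act semisimply on $\mathcal T'\otimes\overline{\mathbb Q}_p$, since Hecke polynomials in weight two have distinct roots [CE].

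On the eigenspace of an eigenform $f$, the representation $\rho$ is the one attached to $f$, and it has determinant $\delta$. As $a_v(f)\ne0$, local–global compatibility [Ca] gives an unramified quotient character of $\rho|_{D_v}$ sending Frobenius to $a_v(f)$. Hence
$$(\rho(\sigma')-\delta(\sigma')\mathrm{ur}(\sigma')^{-1})(\rho(\sigma)-\mathrm{ur}(\sigma))=0\quad\text{on }\mathcal T',$$
where $\mathrm{ur}$ is unramified and sends Frobenius to $U_v^*$. Setting $U_v^*=1$ gives (2.2).

We expand functions at the point
$$o(q)=(\mathbb G_m/q^{M\mathbb Z},\,q,\,\mu_m)\in Y(\mathbb Q((q))).$$
For $b\in\Delta$, let $\infty_b$ be the cusp given by the Tate curve with $P=\zeta^b$ and $C=\mu_m$.

For $a\in\Delta$ and $d\mid m$, let $g_{a,d}\in\mathcal O(Y)^\times$ be the $12M$-th power of the Siegel function of $(E/C[d],aP)$. The product formula [KL, Ch. 2] gives the following, up to roots of unity and powers of $q$:
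$$g_{a,d}(o(q))=\prod_{n>0,\ n\equiv\pm a\ (M)}(1-q^{dn})^{12M},\tag{2.3}$$
$$\text{the leading coefficient of $g_{a,d}$ at $\infty_b$ is }(1-\zeta^{abd})^{12M}.\tag{2.4}$$

### 2.2. Étale cohomology

For $U$ of finite type over $\mathbb Z[1/p]$, put $U_m=U\otimes\mathbb Z/m$. Write $H^i(U,m;\mathcal F)$ for continuous étale cohomology relative to $U_m$, that is, the cohomology of the extension by zero from $U[1/m]$. Abbreviate
$$H(U)=H^2(U,\mathbb Z_p(2)),\qquad H(U,m)=H^2(U,m;\mathbb Z_p(2)).$$
There is an exact sequence
$$H^1(U_m,\mathbb Z_p(2))\to H(U,m)\to H(U)\to H(U_m).\tag{2.5}$$

Let $R=\mathbb Z[\zeta,1/M]$. Let $\Lambda^\sharp$ be $\Lambda$ with $\sigma$ acting by $[\sigma]^{-1}$. Shapiro's lemma gives
$$B_m:=H(R,m)^+=H^2(\mathbb Z[1/M],m;\Lambda^\sharp(2)),$$
and $[a]$ acts through $\zeta\mapsto\zeta^a$.

By Tate [Ta], $B_1=(K_2(R)\otimes\mathbb Z_p)^+$, with symbols corresponding to cup products. In particular every $B_m$ is finite. The subgroup $\mathsf K_M\subset B_1$ is the kernel of the tame symbols, that is, of the maps to $H^2(\mathbb Q_v,\Lambda^\sharp(2))$ for $v\ne p$.

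The Tate dual of $\Lambda^\sharp(2)$ is $A=\Lambda^\vee$, with $G$ acting by $\delta^{-1}$. Poitou–Tate duality [Ne, §6.3] identifies $B_m^\vee$ with the group of families $(c,(t_v)_{v\mid M})$ such that

- $c:G\to A$ is a continuous cocycle unramified outside $Mm$;
- $t_v\in A$, and $c|_{D_v}$ is the coboundary $\partial t_v$;

taken modulo the families $(\partial t,(t)_v)$. A family with $c=0$ pairs with $B_m$ through local duality. The same description holds for $R[1/r]$, with one more entry $t_r$. Forgetting $t_r$ is dual to restriction.

Each $\lambda\in B_m^\vee$ has a unique representative with $t_p=0$. We call its cocycle $c_\lambda$. For $m=1$, the map $\lambda\mapsto c_\lambda$ induces an isomorphism
$$\mathsf K_M^\vee\cong\mathcal Z,\tag{2.6}$$
where $\mathcal Z$ is the group of cocycles $G\to A$ that are unramified outside $M$, vanish on $D_p$, and are coboundaries on each $D_v$.

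## 3. An expansion principle

Let
$$V=H^1(Y_{\overline{\mathbb Q}},\mu_{p^\infty})=\mathrm{Hom}(H_1(Y(\mathbb C),\mathbb Z),\mathbb Q_p/\mathbb Z_p)\supset\mathcal T^\vee .$$
The actions are $\sigma\psi=\chi(\sigma)\,\psi\circ\sigma^{-1}$ and $[a]\psi=\psi\circ\langle a\rangle$.

A class $\psi\in V[p^n]$ is the Kummer class of a function $f\in\overline{\mathbb Q}(X)^\times$ whose divisor on $Y$ is divisible by $p^n$. The function is unique up to $p^n$-th powers. Multiplying by the $p^n$-th power of a polynomial in $j$, we may take $f$ regular on $Y$. After scaling, the coefficients of $f(q):=f(o(q))$ are then integers of a number field.

For the ring of integers $\mathcal O$ of a finite extension of $\mathbb Q_p$, put $W(\mathcal O)=1+q\mathcal O[[q]]$. Weierstrass preparation gives a unique factorization
$$f(q)=c\,q^k\,\Pi(q)\,w(q).\tag{3.1}$$
Here $w\in W(\mathcal O)$, and $\Pi$ is a polynomial with $\Pi(0)=1$ whose roots lie in the open unit disc.

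The Tate curve gives an analytic map from the punctured disc to $Y$. So the multiplicities of the roots of $\Pi$ are divisible by $p^n$, and $\Pi$ is a $p^n$-th power. Define
$$\mathbf e(\psi)=w\otimes p^{-n}\in\varinjlim_{\mathcal O}W(\mathcal O)\otimes\mathbb Q_p/\mathbb Z_p .$$
The map $\mathbf e$ is additive and $D_p$-equivariant. We have $\mathbf e(\psi)=0$ exactly when $w^{1/p^n}$ has integral coefficients.

Putting $q=e^{2\pi i\tau/M}$ identifies $Y(\mathbb C)$ with $\Gamma\backslash\mathfrak H$, where $\Gamma$ is an $\mathrm{SL}_2(\mathbb Z)$-conjugate of $\Gamma_1(M)\cap\Gamma_0(m)$. Thus $\psi$ is a character of $\Gamma$. The next result is our version of the lifting theorem of [CLN].

**Proposition 3.1.** *Suppose that $\mathbf e(\sigma\psi)=0$ for all $\sigma\in G$. Then $\ker\psi$ is a congruence subgroup. Moreover:*

(a) *if $m=1$ and $\psi\in\mathcal T^\vee$, then $\psi=0$;*

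(b) *in general $N_0\psi=0$, for a positive integer $N_0$ depending only on $M$ and $p$.*

*Proof.* The function $h=f^{1/p^n}$ is holomorphic on $\mathfrak H$ and transforms under $\Gamma$ by $\psi$. Its expansion has coefficients in a number field $F$.

The factorization (3.1) is available at every finite place of $F$. At a place not above $p$, the series $w^{1/p^n}$ is automatically integral. At the places above $p$ it is integral by hypothesis. So the coefficients of $h$ are bounded at each finite place. The Gauss norm is multiplicative and $f$ is integral, so the coefficients of $h$ lie in $\mathcal O_F$.

Each conjugate series $h^\sigma$ is a $p^n$-th root of $f^\sigma$. It is therefore holomorphic on $\mathfrak H$, invariant under a subgroup of finite index, and meromorphic at the cusps. The same holds for the traces $\mathrm{Tr}_{F/\mathbb Q}(\beta h)$ with $\beta\in\mathcal O_F$, and these have coefficients in $\mathbb Z$.

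By [CDT, Thm. 1.0.1], a modular form for a finite index subgroup of $\mathrm{SL}_2(\mathbb Z)$ with expansion in $\mathbb Z[[e^{2\pi i\tau/N}]]$, for some $N$, is a form for a congruence subgroup. Apply this to the traces multiplied by a power of the discriminant form. Since $h$ is a linear combination of the traces, $\ker\psi$ is a congruence subgroup.

(a) Here $\ker\psi$ contains all unipotent elements of $\Gamma$, so its cusp widths divide $M$. By Wohlfahrt's theorem [Wo], $\pm\ker\psi$ contains $\Gamma(M)$. As $-1\notin\Gamma$, so does $\ker\psi$. Finally, $\Gamma/\Gamma(M)$ is generated by a unipotent element.

(b) The character $\psi$ extends to the closure of $\Gamma$ in $\mathrm{SL}_2(\widehat{\mathbb Z})$, which is a product of local groups. A factor away from $p$ is $\mathrm{SL}_2(\mathbb Z_r)$, or a pro-$v$ group, or an extension of $\mathbb F_\ell^\times$ by a pro-$\ell$ group. None of these has a character of order $p$, since $p\nmid\ell-1$. The factor at $p$ is an open subgroup of $\mathrm{SL}_2(\mathbb Z_p)$ independent of $m$, and it has finite abelianization. ∎

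For a prime $s$, define the norm operator $F_s$ on power series by $(F_sw)(q)=\prod_{q'^s=q}w(q')$. Thus $F_s(1-q^n)$ equals $1-q^n$ if $s\nmid n$, and $(1-q^{n/s})^s$ if $s\mid n$. Put $(S_sw)(q)=w(q^s)$. Listing the isogenies of the Tate curve gives, in additive notation,
$$\begin{aligned}\mathbf e(\psi\circ U_v^*)&=F_v\,\mathbf e(\psi),\\ \mathbf e(\psi\circ T_\ell)&=F_\ell\,\mathbf e([\ell]\psi),\\ \mathbf e(\psi\circ T_r)&=F_r\,\mathbf e([r]\psi)+S_r\,\mathbf e(\psi).\end{aligned}\tag{3.2}$$

Let $V[I]$ be the subgroup of $V$ killed by $I$. It is stable under $G$ and $\Lambda$.

**Lemma 3.2.** *For $\psi\in V[I]$ there are unique $\nu_n(\psi)\in\mathbb Q_p/\mathbb Z_p$, of bounded order, with*
$$\mathbf e(\psi)=\prod_{p\nmid n}(1-q^n)^{\nu_n(\psi)}.$$
*Define a $\Lambda$-linear map $\mathbf a:V[I]\to A$ by $\mathbf a(\psi)([a])=\nu_1([a]\psi)$. Then $\mathbf a(\sigma\psi)=\mathbf a(\psi)$ for $\sigma\in D_p$. Moreover $\nu_n(\psi)=0$ if $(n,M)>1$, and otherwise*
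$$\nu_n(\psi)=\sum_{d\mid(n,m)}\frac{\mu(d)}d\,\mathbf a(\psi)\big([d][n]^{-1}\big).\tag{3.3}$$

*Proof.* Suppose $p^k\psi=0$. By (3.2), $\mathbf e(\psi)$ is an $F_p$-fixed element of $W(\mathcal O)/p^k$. Let $\mathfrak m$ be the maximal ideal of $\mathcal O$ and $\mathbb F$ its residue field.

The operator $F_p$ maps $1+q\mathfrak m^i[[q]]$ into $1+q\mathfrak m^{i+1}[[q]]$ for $i\geq1$, because the corresponding trace is divisible by $p$. So $F_p-1$ is bijective on the kernel of $W(\mathcal O)\to W(\mathbb F)=1+q\mathbb F[[q]]$. Since $W(\mathbb F)$ is torsion-free, the fixed elements of $W(\mathcal O)/p^k$ inject into $W(\mathbb F)/p^k$.

On $W(\mathbb F)$, the operator $F_p$ is the Frobenius on coefficients. This group is functorially a product of copies of the $p$-typical Witt vectors of $\mathbb F$. Hence the fixed part of $W(\mathbb F)/p^k$ is $W(\mathbb F_p)/p^k$.

Every element of $W(\mathbb F_p)$ is uniquely a product $\prod_{p\nmid n}(1-q^n)^{b_n}$ with $b_n\in\mathbb Z_p$. These products are $F_p$-fixed in $W(\mathcal O)$, and they are fixed by $D_p$. This proves the existence, uniqueness and $D_p$-invariance of the $\nu_n$.

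For a prime $s\ne p$, the operator $F_s$ replaces the exponents $(\nu_n)$ by $(1_{s\nmid n}\nu_n+s\nu_{sn})$. Insert the generators of $I$ in (3.2) and induct on the power of $s$ dividing $n$. This gives
$$\nu_{vn}(\psi)=0,\qquad \nu_{rn}([r]\psi)=\nu_n(\psi),$$
$$\nu_{\ell n}([\ell]\psi)=\nu_n(\psi)-1_{\ell\nmid n}\,\ell^{-1}\nu_n([\ell]\psi).$$
These recursions yield (3.3). ∎

**Corollary 3.3.** *If $z\in V[I]$ is fixed by $G$, then*
$$12MN_0\,z=N_0\sum_{a\in\Delta}\sum_{d\mid m}g_{a,d}\otimes\frac{\mu(d)}d\,\mathbf a(z)([a]^{-1}),$$
*where $\mathcal O(Y)^\times\otimes\mathbb Q_p/\mathbb Z_p$ maps to $V$ by Kummer theory.*

*Proof.* By (2.3) and (3.3), the class $12Mz$ and the double sum have the same image under $\mathbf e$. Both are fixed by $G$. Apply Proposition 3.1(b) to their difference. ∎

## 4. The map $\Upsilon$

Let $\mathcal P_m\subset V[I]$ be the dual of $(\mathcal T/I\mathcal T)^+$. It consists of the $\psi\in\mathcal T^\vee$ that kill $I\mathcal T$ and satisfy $\psi\circ\iota=\psi$.

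**Lemma 4.1.** *For $\psi\in\mathcal P_m$ and $\sigma,\sigma'\in G$,*
$$\psi\circ(\rho(\sigma)-1)(\rho(\sigma')-\delta(\sigma'))=0 .$$

*Proof.* Let $\Lambda[G]$ act on $\mathcal T/I\mathcal T$ through $\rho$. Let $x\mapsto x^*$ be the anti-involution of $\Lambda[G]$ with $\sigma^*=\delta(\sigma)\sigma^{-1}$. By (2.1) and Chebotarev's theorem, $x+x^*$ acts as $\mathbf 1(x)+\delta(x)$, where $\mathbf 1$ is the augmentation.

Put $i_\pm=(1\pm\iota)/2$, so that $i_+^*=i_-$. Applying the relation to $i_\pm xi_\pm$ gives the identities of operators
$$i_+xi_+=\mathbf 1(x)\,i_+,\qquad i_-xi_-=\delta(x)\,i_- .$$
Therefore $i_+(\sigma-1)=i_+\sigma i_-$, and
$$i_+\sigma i_-\sigma'i_+=i_+\sigma\sigma'i_+-i_+\sigma i_+\sigma'i_+=0.$$
Hence $i_+\sigma i_-\sigma'=\delta(\sigma')\,i_+\sigma i_-$. As $\psi=\psi\circ i_+$, the lemma follows. ∎

For $\psi\in\mathcal P_m$ put
$$z_\sigma=\psi\circ(\rho(\sigma)^{-1}-1)=\delta(\sigma)^{-1}\sigma\psi-\psi .$$
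Lemma 4.1 says that $z_\sigma\in V[I]$ is fixed by $G$. Consequently $z_{\sigma\sigma'}=z_\sigma+\delta(\sigma)^{-1}z_{\sigma'}$. Define
$$c_\psi(\sigma)=\delta(\sigma)^{-1}\mathbf a(\sigma\psi-\psi)=\mathbf a(z_\sigma)-(\delta(\sigma)^{-1}-1)\,\mathbf a(\psi).$$
This is a cocycle $G\to A$. It is unramified outside $Mm$, vanishes on $D_p$, and depends $\Lambda$-linearly on $\psi$.

**Proposition 4.2.** *For $m=1$, the map $\psi\mapsto c_\psi$ is an injection $\mathcal P_1\to\mathcal Z$.*

*Proof.* Let $v\ne p$. Subtracting (2.2) from Lemma 4.1 gives $\psi\circ\rho(\sigma\sigma')=\psi\circ\rho(\sigma'\sigma)$ for $\sigma,\sigma'\in D_v$. So $c_\psi|_{D_v}$ factors through $D_v^{\rm ab}\cong\mathbb Z_v^\times\times\widehat{\mathbb Z}$.

The Sylow $p$-subgroup of $\mathbb Z_v^\times$ injects into $\Delta$. Thus $A$ is coinduced for it, and $H^1(\mathbb Z_v^\times,A)=0$. The group $A^{\mathbb Z_v^\times}$ is divisible, and Frobenius acts on it by $v^{-1}$ times an automorphism of finite order. So $H^1(\widehat{\mathbb Z},A^{\mathbb Z_v^\times})=0$ as well. Hence $H^1(D_v^{\rm ab},A)=0$, and $c_\psi\in\mathcal Z$.

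Suppose $c_\psi=0$. Then $\mathbf a(\sigma\psi)=\mathbf a(\psi)$ for every $\sigma\in G$. Since $\iota\psi=-\psi$, all these values vanish. By Lemma 3.2, $\mathbf e(\sigma\psi)=0$ for every $\sigma$. Proposition 3.1(a) gives $\psi=0$. ∎

Using (2.6), we define $\Upsilon:\mathsf K_M\to\mathsf P_M$ as the dual of this injection. It is surjective.

## 5. A relative version of $\varpi$

### 5.1. Modular symbols

Consider triples $\xi=(L,P,C)$, where $L\subset\mathbb Q^2$ is a lattice, $P\in\mathbb Q^2/L$ has order $M$, and $C\subset\mathbb Q^2/L$ is cyclic of order $m$. The embeddings $(a,b)\mapsto a\tau+b$ turn $\xi$ into a map $\mathfrak H\to Y(\mathbb C)$. For $\alpha,\beta\in\mathbb P^1(\mathbb Q)$, let $[\xi;\alpha,\beta]\in\widetilde{\mathcal T}$ be the image of the path from $\alpha$ to $\beta$.

We identify $\alpha$ with the line $a\alpha+b=0$ in $\mathbb Q^2$. Thus $\infty=\mathbb Q(0,1)$ and $0=\mathbb Q(1,0)$. Call $\alpha$ *bad* for $\xi$ if $P$ lies in the image of this line, and *good* otherwise. Let $\mathcal T^\circ\subset\widetilde{\mathcal T}$ be the homology relative to the good cusps. It contains $\mathcal T$ and is stable under our Hecke operators.

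For $m=1$, the Manin symbol $[a:b]$ is $[(\mathbb Z^2,(a,b)/M);0,\infty]$.

### 5.2. Classes on tori

For a regular connected scheme $U$ of finite type over $\mathbb Z[1/p]$, let $\mathcal H(U)=\varinjlim H(U')$, the limit over dense open subsets $U'$. By absolute purity [Fu] and the vanishing of $H^0(-,\mathbb Z_p(1))$, the group $H(U)$ injects into $\mathcal H(U)$. Its image consists of the classes with zero residue along every prime divisor.

Residues of cup products of Kummer classes are tame symbols. Residues commute with traces, and they commute with pullbacks up to the ramification index.

Let $\mathbb T_L=L\otimes\mathbb G_m$ over $\mathbb Z[1/p]$. Choose coordinates $x,y$ and put $\Omega=x\cup y$. Call a class *even* if it is fixed by inversion on the torus. Since $H(\mathbb Z[1/p])=H(\mathbb F_\ell)=0$, the Künneth formula shows that the even part of $H(\mathbb T_L)$ is $\mathbb Z_p\Omega$. The same holds over $\mathbb F_\ell$. So *an even class is determined modulo $\Omega$ by its residues*.

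Let $u(t)$ be one half of the Kummer class of $(1-t)(1-t^{-1})$. A line $\alpha$ gives a subtorus $\mathbb T_\alpha\cong\mathbb G_m$, with a coordinate $t$ that is unique up to inversion. Following [SV], let
$$\Theta_L\{\alpha,\beta\}\in\mathcal H(\mathbb T_L)/\mathbb Z_p\Omega$$
be the even class with residue $u(t)$ along $\mathbb T_\beta$, residue $-u(t)$ along $\mathbb T_\alpha$, and no other residues.

If there are coordinates with $\mathbb T_\beta=\{x=1\}$ and $\mathbb T_\alpha=\{y=1\}$, this class is $u(x)\cup u(y)$. In general it is a sum of such classes, by continued fractions.

We suppress pullbacks along the isogenies $\mathbb T_L\to\mathbb T_{L'}$ for $L\subset L'$. For fixed $\alpha,\beta$ and any prime $s$, we have, modulo $\Omega$,
$$\sum_{[L':L]=s}\Theta_{L'}=s\,\Theta_L+\Theta_{s^{-1}L},\tag{5.1}$$
$$\varphi_*\Theta_{L'}=\Theta_L\quad\text{for }L'\subset L,\ \ \varphi:\mathbb T_{L'}\to\mathbb T_L,\tag{5.2}$$
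$$\Theta_{L'}=\ell\,\Theta_L\quad\text{over }\mathbb F_\ell,\ \text{ if }[L':L]=\ell.\tag{5.3}$$

To prove these, compare the residues coming from one endpoint, whose subtorus we write as $\{x=1\}$. The isogenies of degree $s$ are $(x,y^s)$ and $(x^s,x^jy)$ for $0\le j<s$.

- In (5.1), both sides have residue $u(y^s)+s\,u(y)$ along $x=1$. Both have residue $u(y^s)$ along the rest of $x^s=1$.
- For (5.2), the norm of $u(t)$ under an isogeny of $\mathbb G_m$ is $u(t)$.
- For (5.3), over $\mathbb F_\ell$ we have $u(y^\ell)=\ell\,u(y)$, and the divisor $x^\ell=1$ is $\ell$ times the divisor $x=1$.

Given $C$, define $L_d\supset L$ by $L_d/L=C[d]$, and put
$$\Xi_{L,C}\{\alpha,\beta\}=\sum_{d\mid m}\frac{\mu(d)}d\,\Theta_{L_d}\{\alpha,\beta\}.$$

By (5.3), any representative of this class restricts to a multiple of $\Omega$ over each $\mathbb F_\ell$. The multiple is independent of $\ell$. Indeed, it is read off from the iterated residue at $x=0$ and then $y=0$. For nontrivial characters $x',y'$, this iterated residue of $u(x')\cup u(y')$ depends only on leading monomials, so it is the same in every characteristic.

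Thus, for $m>1$, there is a unique representative that vanishes modulo $m$, and we always use it. Identities modulo $\Omega$ between these representatives then hold exactly. For $m=1$ the choice does not matter, because $\Omega$ restricts to zero on torsion points and on one-dimensional subtori.

### 5.3. Specialization

Let $\mathcal C\subset B_m$ be the image of $H^1(\mathbb Z/m,\mathbb Z_p(2))$. It is fixed by $\Delta$ and maps to zero in $B_1$.

Let $U$ be an open subscheme of a split torus, and let $\mathbf s\in U(R)$. The group $H^1(U_{\overline{\mathbb F}_\ell},\mathbb Z_p(1))$ is the group of units modulo constants, tensored with $\mathbb Z_p$. It is torsion-free, and Frobenius acts on it with finite order. So its Tate twist has no Frobenius invariants, and
$$H^1(U_m,\mathbb Z_p(2))=H^1(\mathbb Z/m,\mathbb Z_p(2)).$$

Suppose $\Xi\in H(U)$ vanishes on $U_m$. Lift it to $H(U,m)$, pull back by $\mathbf s$, and project to the plus part. By (2.5), the result
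$$\mathbf s^\sharp\Xi\in B_m/\mathcal C$$
does not depend on the lift. The operation is therefore additive. It is compatible with pullback along morphisms between such schemes $U$, and with traces along finite étale maps. The same construction applies with $R[1/r]$ in place of $R$.

For $\xi=(L,P,C)$, let $\mathbf s_P=\exp(2\pi iP)\in\mathbb T_L(R)$. If $\alpha$ is good, a primitive character of $\mathbb T_{L_d}$ with kernel $\mathbb T_\alpha$ takes a value $\zeta^k\ne1$ at $\mathbf s_P$, and $1-\zeta^k\in R^\times$. So for good $\alpha,\beta$ we may define
$$\varpi_m[\xi;\alpha,\beta]=\mathbf s_P^\sharp\,\Xi_{L,C}\{\alpha,\beta\}.$$

**Proposition 5.1.** *This defines a $\Lambda$-linear map $\varpi_m:\mathcal T^\circ\to B_m/\mathcal C$. It is invariant under $\iota$ and kills $I\mathcal T^\circ$. We have $\varpi_1=\varpi$, and the composite of $\varpi_m$ with the map to $B_1$ is $\sum_{d\mid m}\frac{\mu(d)}d\,\varpi\circ\pi_d$.*

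*Proof.* The rule is additive in paths and invariant under $\mathrm{GL}_2(\mathbb Q)$. Hence it defines a map on the homology of $X$ minus the bad cusps, relative to the good cusps. We must show that it kills the loops around the bad cusps.

Such a loop is $[\xi;\beta,\gamma\beta]$, where $\beta$ is good and $\gamma$ is a unipotent automorphism of $\xi$ fixing a bad line $\alpha$. Write $\mathbb T_\alpha=\{x=1\}$, and note that $\mathbf s_P\in\mathbb T_\alpha(R)$. Consider
$$\mathrm{sp}:\mathcal H(\mathbb T_L)\to\mathcal H(\mathbb T_\alpha),\qquad \mathrm{sp}(\Xi)=\mathrm{Res}_{x=1}\big((1-x)\cup\Xi\big).$$
On classes regular along $\mathbb T_\alpha$, this is restriction. On a cup product of two functions, it replaces each function by its leading coefficient with respect to $1-x$.

The automorphism $\gamma$ fixes the function $x$ and fixes $\mathbb T_\alpha$ pointwise, so $\mathrm{sp}$ is $\gamma$-invariant. Therefore
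$$\Xi\{\beta,\gamma\beta\}=\gamma_*\Xi\{\alpha,\beta\}-\Xi\{\alpha,\beta\}$$
restricts to zero on $\mathbb T_\alpha$, and $\mathbf s_P^\sharp$ kills it. So $\varpi_m$ is well defined.

The point $\mathbf s_{aP}$ is the conjugate of $\mathbf s_P$ under $\zeta\mapsto\zeta^a$, which gives $\Lambda$-linearity. Complex conjugation acts on symbols through $\mathrm{diag}(-1,1)$, which gives invariance under $\iota$.

Applying (5.1) to each $L_d$ gives $\varpi_m\circ T_r=(r+[r])\varpi_m$.

For $T_\ell$, first take $m=\ell$. Summing over the $\ell$ lattices $L'\ne L_\ell$ with $[L':L]=\ell$, and using (5.1), we get
$$\sum_{L'}\Xi_{L',C}=\sum_{L'}\Theta_{L'}-\Theta_{\ell^{-1}L}=\ell\,\Theta_L-\Theta_{L_\ell}=\ell\,\Xi_{L,C}.$$
For general $m$, apply this to each $L_d$ with $d\mid m/\ell$.

For $U_v^*$, the relevant isogeny $\varphi:\mathbb T_{L'}\to\mathbb T_L$ is étale over $\mathbb Z[1/M]$. By (5.2) and base change, $\varphi_*\Xi_{L',C'}=\Xi_{L,C}$. The fibre of $\varphi$ over $\mathbf s_P$ consists of the $v$ points $\mathbf s_{P'}$. Hence $\varpi_m\circ U_v^*=\varpi_m$.

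Finally, $\varpi_1[a:b]=u(\zeta^a)\cup u(\zeta^b)=\{1-\zeta^a,1-\zeta^b\}^+$. The last assertion follows from the definition of $\Xi$. ∎

For $m=1$, this construction and proof also apply when $p\nmid M$, with $R[1/p]$ in place of $R$.

We record the level compatibility of [LW] in our notation. Define $\pi:X_1(Mp)\to X_1(M)$ by $(E,P)\mapsto(E/\langle MP\rangle,P)$. If $p\nmid M$, let $\pi'$ send $(E,P)$ to $E$ with the prime-to-$p$ component of $P$. Then, on $H_1(X_1(Mp),\mathbb Z_p)$,
$$\mathrm{Norm}\circ\varpi=\begin{cases}\varpi\circ\pi&\text{if }p\mid M,\\ \varpi\circ(\pi-\pi')&\text{if }p\nmid M.\end{cases}\tag{5.4}$$

To see this, take $(L',P')$ of level $Mp$, put $L=L'+\mathbb Z\,MP'$, and specialize (5.2). The fibre consists of the points $\mathbf s_{kP'}$ with $k\equiv1\bmod M$. Those of order $Mp$ form one Galois orbit over $\mathbb Q(\zeta)$. If $p\nmid M$ there is one further point, which accounts for $\pi'$.

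### 5.4. A path ending at a bad cusp

For $a$ prime to $M$, let $\xi_a=(\mathbb Z^2,(0,a/M),\langle(0,1/m)\rangle)$ and $e_a=[\xi_a;0,\infty]$. This is a path from a good cusp to $\infty_a$. Put
$$u_m(y)=\sum_{d\mid m}\frac{\mu(d)}d\,u(y^d).$$
This class vanishes modulo $m$. Since $H^0(U_m,\mathbb Z_p(1))=0$, it lifts uniquely to a relative class in $H^1(U,m;\mathbb Z_p(1))$, on any $U$ where it is defined.

**Lemma 5.2.** *Let $r\equiv1\bmod M$, and put $\eta_r=T_r-r-1$. Then $\eta_re_a\in\mathcal T^\circ$. Writing $(r)$ for the Kummer class of $r$, we have*
$$\varpi_m(\eta_re_a)=(1-r)\cdot(r)\cup u_m(\zeta^a)\qquad\text{in }H(R[1/r],m)^+/\mathcal C .$$

*Proof.* Write $\xi_a=(L,P,C)$. Then $\Xi_{L,C}\{0,\infty\}=u(x)\cup u_m(y)$.

Consider the lattices containing $L$ with index $r$. One has coordinates $(x,y^r)$, and it contributes $e_{ra}=e_a$ to $T_re_a$. The others are
$$L^j=\mathbb Z^2+\mathbb Z\,(1,-j)/r\qquad(0\le j<r),$$
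with coordinates $(x^r,x^jy)$. Since $[(L^j,P,C);j,\infty]=e_a$, we obtain
$$\eta_re_a=\sum_j[(L^j,P,C);0,j]\in\mathcal T^\circ .$$

By (5.1), the class $\sum_j\Xi_{L^j,C}\{0,j\}$ equals
$$r\,u(x)\cup u_m(y)+\big(u(x^r)-u(x)\big)\cup u_m(y^r)-\sum_ju(x^r)\cup u_m(x^jy).$$
We restrict it to $x=1$ using $\mathrm{sp}$, which replaces $u(x)$ by $0$ and $u(x^r)$ by $(r)$. The result is
$$(r)\cup\big(u_m(y^r)-r\,u_m(y)\big).$$
The same expression defines a lift to relative cohomology. Now set $y=\zeta^a$. ∎

## 6. The reciprocity law up to a uniform error

For $\sigma\in G_\infty$, let $\kappa_\sigma:H^1(R,\mathbb Z_p(1))\to\mathbb Z_p$ be evaluation of cocycles at $\sigma$. Put
$$k_\sigma=\sum_{a\in\Delta}\kappa_\sigma(u(\zeta^a))\,[a]^{-1}\in\Lambda .$$
This is the value at $\sigma$ of $u(\zeta)$, viewed in $H^1(\mathbb Z[1/M],\Lambda^\sharp(1))$ by Shapiro's lemma. Let $\mathfrak k\subset\Lambda$ be the ideal generated by all the $k_\sigma$. It does not depend on $m$.

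**Proposition 6.1.** *There is a universal sign $\epsilon$ with the following property. Put $N_1=12M^3(M+2)N_0$. Let $\lambda\in(B_m/\mathcal C)^\vee$, and let $\psi=\lambda\circ\varpi_m|_{\mathcal T}\in\mathcal P_m$. Then, for all $b\in\Delta$,*
$$N_1\,([b]-1)\,\mathfrak k\cdot(c_\psi-\epsilon\,c_\lambda)=0 .$$

*Proof.* Below, $\pm$ denotes signs that depend only on the conventions for Kummer theory and duality.

Choose $n$ with $p^n\lambda=0$, and fix $\sigma\in G_\infty$. By Chebotarev's theorem, there is a prime $r\equiv1\bmod Mmp^n$ with a Frobenius element $\mathrm{Fr}$ such that

- $c_\lambda(\mathrm{Fr})=c_\lambda(\sigma)$;
- $\mathrm{Fr}$ and $\sigma$ act in the same way on $\widetilde{\mathcal T}/p^n$, and on the $p^n$-th roots of all the $1-\zeta^a$.

Choose $e'\in\mathcal T^\circ$ so that $e=e_b-e_1+e'$ is a path from $\infty_1$ to $\infty_b$. By (2.1),
$$\eta_re=(1-r\,\mathrm{Fr}^{-1})(\mathrm{Fr}-1)e\in\mathcal T .\tag{6.1}$$
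Put $w=u_m(\zeta^b)-u_m(\zeta)$. Under Shapiro's lemma, its value at $\sigma$ is
$$k'_\sigma=([b]-1)\,\omega_m\,k_\sigma .$$
We compute $\psi(\eta_re)$ in two ways.

*Step 1: by duality.* As $A$ is divisible, we can choose $t_r\in A$ with $c_\lambda(\mathrm{Fr})=(r^{-1}-1)t_r$. Adjoining $t_r$ to the family of $\lambda$ extends $\lambda$ to a character $\tilde\lambda$ of $H(R[1/r],m)^+$. Since $\eta_r\in I$, we have $\varpi_m(\eta_re')=0$. So Lemma 5.2 gives
$$\psi(\eta_re)=\big((1-r)\tilde\lambda\big)\big((r)\cup w\big).$$

The normalized family of $\lambda$ is killed by $p^n$, and hence by $1-r$. So the family of $(1-r)\tilde\lambda$ has only one nonzero entry. This entry is at $r$, and it equals
$$(1-r)t_r=r\,c_\lambda(\mathrm{Fr})=c_\lambda(\sigma).$$
The local pairing at $r$ is computed by the tame symbol of $(r)\cup w$, that is, by the value of $w$ at $\mathrm{Fr}$. Therefore
$$\psi(\eta_re)=\pm\,c_\lambda(\sigma)(k'_\sigma).\tag{6.2}$$

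*Step 2: by the Galois action.* Since $\mathcal T\cap p^n\widetilde{\mathcal T}=p^n\mathcal T$, equation (6.1) gives
$$\psi(\eta_re)=-z_\sigma(\sigma e-e).$$
Here $z_\sigma$ is fixed by $G$, and $\mathbf a(z_\sigma)=c_\psi(\sigma)$. By Corollary 3.3, $12MN_0z_\sigma$ is the Kummer class modulo $p^n$ of
$$g=\prod_{a,d}g_{a,d}^{\,N_0n_{a,d}},$$
where the $n_{a,d}$ are integers with $n_{a,d}/p^n=\frac{\mu(d)}d\,c_\psi(\sigma)([a]^{-1})$ in $\mathbb Q_p/\mathbb Z_p$.

As $z_\sigma\in\mathcal T^\vee$, the divisor of $g$ on $X$ is divisible by $p^n$. So the $p^n$-th roots of $g$ define a $\mu_{p^n}$-torsor over all of $X$. Its monodromy along $\sigma e-e$ is the difference between the actions of $\sigma$ on its fibres at the two ends of $e$. The fibre at a cusp is the torsor of $p^n$-th roots of the leading coefficient of $g$.

By (2.4), this monodromy is $\pm12MN_0$ times
$$\sum_{a,d}\frac{\mu(d)}d\,c_\psi(\sigma)([a]^{-1})\;\kappa_\sigma\big(u(\zeta^{abd})-u(\zeta^{ad})\big)=c_\psi(\sigma)(k'_\sigma).$$
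Hence
$$12MN_0\,\psi(\eta_re)=\pm12MN_0\,c_\psi(\sigma)(k'_\sigma).\tag{6.3}$$

*Step 3: separating the variables.* Let $\epsilon$ be the product of the signs in (6.2) and (6.3). Put
$$D=12MN_0\,([b]-1)\,(c_\psi-\epsilon c_\lambda).$$
Apply (6.2) and (6.3) to all the characters $[a]\lambda$, and recall that $\omega_m$ is a unit. We get $k_\sigma D(\sigma)=0$ in $A$, for all $\sigma\in G_\infty$. Both $k$ and $D$ are homomorphisms on $G_\infty$, so
$$k_\sigma D(\sigma')+k_{\sigma'}D(\sigma)=0\qquad(\sigma,\sigma'\in G_\infty).$$

Choose $\sigma_0\in D_p$ fixing $\zeta$, with $\chi(\sigma_0)=1+M$. Conjugating $\sigma$ by $\sigma_0$ multiplies $k_\sigma$ by $1+M$, and multiplies $D(\sigma)$ by $(1+M)^{-1}$. Comparing the two resulting relations gives $M(M+2)\,k_\sigma D(\sigma')=0$.

Thus the cocycle $D'=M(M+2)k_\sigma D$ vanishes on $G_\infty$, and so factors through $G^{\rm ab}$. It also vanishes at $\sigma_0$. For any $\sigma''\in G$, comparing its values at $\sigma_0\sigma''$ and $\sigma''\sigma_0$ gives $(1+M)^{-1}D'(\sigma'')=D'(\sigma'')$. So $MD'=0$, which is the assertion. ∎

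## 7. Removing the error

### 7.1. Choice of the levels

For each $v\ne p$, choose $h_v\ge1$ such that $v^{h_v}\equiv1$ modulo the prime-to-$v$ part of $M$. Choose $M_0=Mp^i$ with $\mathrm{ord}_pM_0\ge\mathrm{ord}_p(v^{h_v}-1)$ for all these $v$. Choose $k\geq1$ such that $p^k$ kills $B_1$, and put $M'=M_0p^k$.

Objects of level $M'$ carry a prime: $\Delta'$, $\Lambda'$, $A'$, $B'_m$, $\mathfrak k'$ and so on. Let $\gamma$ generate the kernel of $\Delta'\to(\mathbb Z/M_0)^\times/\pm1$. This kernel is cyclic of order $p^k$.

**Lemma 7.1.** *There is $j\geq0$ with $p^j(\gamma-1)\in\mathfrak k'$.*

*Proof.* It suffices to show that $\theta(\mathfrak k')\ne0$ for every character $\theta$ of $\Delta'$ with $\theta(\gamma)\ne1$.

The Kummer map $R'^\times\otimes\mathbb Q_p\to\mathrm{Hom}(G_\infty,\mathbb Q_p)$ is injective, because $H^1(\mathrm{Gal}(\mathbb Q^{\rm ab}/\mathbb Q(\zeta')),\mathbb Q_p(1))=0$. So it is enough that the $\theta$-component of $|1-\zeta'|^2$ in $R'^\times\otimes\overline{\mathbb Q}$ be nonzero.

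View $\theta$ as a primitive Dirichlet character. The sum $\sum_a\theta^{-1}(a)\log|1-\zeta'^a|$ is a nonzero multiple of
$$L(1,\theta)\prod_{v\mid M}(1-\bar\theta(v)),$$
and $L(1,\theta)\ne0$. The character $\theta$ is ramified at $p$. For $v\neq p$, the choice of $M_0$ makes $\gamma$ a power of $v$ modulo the prime-to-$v$ part of $M'$. So $\theta(v)=1$ would force $\theta(\gamma)=1$. Hence the product is nonzero. ∎

Fix such a $j$, and put
$$\mathfrak t=N_1'\,p^j(\gamma-1)^3\in\Lambda'.$$
This element is chosen before $m$.

**Lemma 7.2.** *There is an $m$, admissible for $M'$, such that the composite $B'_m\to B'_1\xrightarrow{\rm Norm}B_1$ kills $B'_m[\mathfrak t]$.*

*Proof.* Put $Q=(\Lambda'^\sharp/\mathfrak t)(2)$. We have $H^1(R',\mathbb Q_p(2))^+=0$, by the finiteness of $K_2(R')$ and the global Euler characteristic formula. As $Q\otimes\mathbb Q_p$ is a direct summand of $\Lambda'^\sharp(2)\otimes\mathbb Q_p$, the group $H^1(\mathbb Z[1/M],Q)$ is finite.

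We claim that each nonzero class $h$ in this group has nonzero image in $H^1(\mathbb F_\ell,Q)$ for some prime $\ell\equiv-1\bmod M_0$.

Choose $n$ such that $h$ stays nonzero with coefficients in $Q_n=Q/p^n$. This module is induced from the Galois group of $\mathbb Q(\mu_{M_0})^+$, because $\mathfrak t\in\mathbb Z_p[\gamma]$. So $h$ stays nonzero on $G_0=\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q(\mu_{M_0}))$.

The group $G_0$ acts on $Q_n$ through a cyclic quotient. Hence there is $\sigma\in G_0$ with $h(\sigma)\notin(\sigma-1)Q_n$. Indeed, if $h$ is nonzero on the kernel of the action, take $\sigma$ in that kernel. Otherwise $h$ is inflated from the cyclic quotient, and we take a lift of a generator.

Complex conjugation acts trivially on $Q_n$, so $h(\iota)=0$. Therefore $h(\iota\sigma)\notin(\iota\sigma-1)Q_n$. Any prime $\ell$ with a Frobenius element close enough to $\iota\sigma$ proves the claim.

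Let $m$ be the product of the distinct primes obtained, one for each $h$. It is admissible for $M'$. By construction, $H^1(\mathbb Z[1/M],Q)$ injects into $H^1(\mathbb Z/m,Q)$. Hence
$$H^1(\mathbb Z[1/M],m;Q)\to H^1(\mathbb Z[1/M],Q)\quad\text{is zero.}\tag{7.1}$$

The annihilator of $\mathfrak t$ in $\Lambda'$ is generated by $\mathcal N=\sum_{i=0}^{p^k-1}\gamma^i$. So there is an exact sequence
$$0\to(\Lambda'^\sharp/\mathcal N)(2)\xrightarrow{\ \mathfrak t\ }\Lambda'^\sharp(2)\to Q\to0 .$$

Let $x\in B'_m$ with $\mathfrak tx=0$. Its image in $H^2(\mathbb Z[1/M],m;(\Lambda'^\sharp/\mathcal N)(2))$ is the boundary of a class in $H^1(\mathbb Z[1/M],m;Q)$. By (7.1), $x$ maps to zero in
$$H^2(\mathbb Z[1/M],(\Lambda'^\sharp/\mathcal N)(2))=B'_1/\mathcal NB'_1 .$$
The equality holds because the $p$-cohomological dimension is two. Finally, the norm maps $\mathcal NB_1'$ into $p^kB_1=0$. ∎

### 7.2. Proof of Theorem C, and of Theorem A when $p\mid M$

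Let $\lambda\in B_1^\vee$, and let $\psi=\lambda\circ\varpi\in\mathcal P_1$. Take $m$ as in Lemma 7.2, and let $\lambda_1$ be the pullback of $\lambda$ to $B_m'$. Put $\psi_1=\lambda_1\circ\varpi'_m$.

The character $\lambda_1$ kills $B'_m[\mathfrak t]$. So $\lambda_1=\mathfrak t\lambda_2$ for some $\lambda_2\in(B_m')^\vee$. The character $\lambda_3=(\gamma-1)\lambda_2$ kills $\mathcal C'$, since $\gamma$ fixes $\mathcal C'$. We have
$$\lambda_1=N'_1(\gamma-1)\cdot p^j(\gamma-1)\cdot\lambda_3 .$$
Apply Proposition 6.1 at level $M'$ to $\lambda_3$, with $b=\gamma$. By Lemma 7.1 and $\Lambda'$-linearity,
$$c_{\psi_1}=\epsilon\,c_{\lambda_1}.$$

Embed $A$ in $A'$ by the dual of $\Lambda'\to\Lambda$. The map $\Lambda'\to\Lambda$ induces the norm, so $c_{\lambda_1}=c_\lambda$ by functoriality of duality. By Proposition 5.1 and (5.4),
$$\psi_1=\sum_{d\mid m}\frac{\mu(d)}d\,\psi\circ\pi\circ\pi_d ,$$
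where $\pi:X_1(M')\to X_1(M)$ is the map $(E,P)\mapsto(E/\langle MP\rangle,P)$.

The morphism $\pi\circ\pi_d$ is defined over $\mathbb Q$, commutes with the diamond operators, and sends $o(q)$ to $o(q^d)$. So only the term $d=1$ contributes to $\nu_1$. Hence $\mathbf a(\sigma\psi_1)=\mathbf a(\sigma\psi)$ for all $\sigma\in G$, and $c_{\psi_1}=c_\psi$. We conclude that
$$c_{\lambda\circ\varpi}=\epsilon\,c_\lambda\qquad\text{for all }\lambda\in B_1^\vee .$$

By (2.6) and the definition of $\Upsilon$, this says that $\varpi\circ\Upsilon=\epsilon$. The map $\Upsilon$ is surjective by Proposition 4.2. So both maps are isomorphisms. ∎

### 7.3. Proof of Theorem A when $p\nmid M$

By Ihara's lemma ([Ri]; see also [LW, proof of Thm. 1.2]), the map
$$\pi-\pi':H_1(X_1(Mp),\mathbb Z_p)\to H_1(X_1(M),\mathbb Z_p)$$
is surjective. It commutes with complex conjugation and with the Hecke operators away from $p$. It is invariant under the diamond operators in $(\mathbb Z/p)^\times$.

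The moduli description gives
$$\pi'\circ U_p^*=p\langle p\rangle^{-1}\pi,\qquad \pi\circ U_p^*=\langle p\rangle^{-1}T_p\circ\pi-\pi' .$$
Hence
$$(\pi-\pi')\circ(U_p^*-1)=\langle p\rangle^{-1}(T_p-p-\langle p\rangle)\circ\pi .$$
So $\pi-\pi'$ induces a surjection from the coinvariants $(\mathsf P_{Mp})_{(\mathbb Z/p)^\times}$ onto $\mathsf P_M$.

By (5.4), the composite of this surjection with $\varpi:\mathsf P_M\to\mathsf K_M$ is
$$(\mathsf P_{Mp})_{(\mathbb Z/p)^\times}\xrightarrow{\ \varpi\ }(\mathsf K_{Mp})_{(\mathbb Z/p)^\times}\xrightarrow{\ \rm Norm\ }\mathsf K_M .$$
The first arrow is an isomorphism by §7.2. The second is an isomorphism because $p-1$ is prime to $p$. Therefore $\varpi:\mathsf P_M\to\mathsf K_M$ is an isomorphism. ∎

Corollary B follows from the case $M=p$ and Tate's isomorphism $K_2(\mathbb Z[\mu_p])/p\cong\mathrm{Cl}(\mathbb Q(\mu_p))\otimes\mu_p$. For $p=3$ this group is zero.
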